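\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\wM}{\widehat M}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\claim}[2]{\medskip\noindent{\bf Claim #1.} {\em #2}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Scattered spaces of width $\ka$ and height $\ka^{+++}$}
\author{Claude}
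\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mart\'{\i}nez and Soukup showed that there can be locally Lindel\"of scattered
P-spaces (LLSP spaces) of width $\om_1$ and every height below $\om_4$. We go one
cardinal further, by a forcing that works for every regular width. In particular,
each of the following is relatively consistent with ZFC:

\vspace{1mm}
(1) $2^{\om_1}$ is as large as we wish, and an LLSP space of width $\om_1$ and
height $\al>0$ exists if and only if $\al<\om_5$.

\vspace{1mm}
(2) $2^{\om}$ is as large as we wish, and a locally compact scattered space of
width $\om$ and height $\al>0$ exists if and only if $\al<\om_4$.

\vspace{1mm}
We also prove that, over a model of GCH, the chain condition of our forcing cannot
be improved, and that no forcing with this chain condition gives taller spaces.
\end{abstract}

\maketitle

\section{Introduction}

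A basic question on cardinal sequences asks how tall a scattered space can be when
all its Cantor-Bendixson levels are small. We write $I_\al(X)$ for the $\al$-th level
of a scattered space $X$. The {\em height} of $X$ is the first $\al$ with
$I_\al(X)=\emptyset$, and its {\em width} is the supremum of the sizes of its levels.

Let $\ka$ be an infinite regular cardinal. We call a set {\em small} if it has size
less than $\ka$. A space is {\em $\ka$-compact} if each open cover has a small
subcover. By a {\em $(\ka,\al)$-space} we mean a 0-dimensional, Hausdorff, locally
$\ka$-compact scattered space of width $\ka$ and height $\al$ in which small
intersections of open sets are open. For $\ka=\om$ we get the locally compact
scattered (LCS) spaces, and for $\ka=\om_1$ the locally Lindel\"of scattered P-spaces
(LLSP spaces). In these two cases 0-dimensionality is automatic; for the second, see
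\cite[Proposition 1.1]{MS1}. A {\em cone} on a point $x$ is a $\ka$-compact clopen
neighbourhood of $x$ whose other points lie in lower levels. Every point has a base of
cones.

Juh\'asz and Weiss \cite{JW} constructed $(\om,\al)$-spaces in ZFC for all
$\al<\om_2$. Baumgartner and Shelah \cite{BS} forced an $(\om,\om_2)$-space, and
Mart\'{\i}nez \cite{Ma} extended this to all heights below $\om_3$.
Mart\'{\i}nez and Soukup \cite{MS1} obtained $(\om_1,\al)$-spaces in ZFC for
$\al<\om_3$, and in a generic extension of $L$ for $\al<\om_4$. They noted that their
arguments give all heights below $\ka^{+++}$ for any uncountable regular $\ka$, and
they continued the study of LLSP spaces in \cite{MS2}. For locally compact spaces of
uncountable width $\ka$ and height $\ka^{++}$, see Mota and Weiss \cite{MW}.

None of these constructions reaches height $\ka^{+++}$. As far as we know, the
consistency of that height was open for every $\ka$; for $\ka=\om$ this is a
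long-standing problem on superatomic Boolean algebras. Our main result is the
following.

\begin{theorem}\label{main}
Assume $V=L$. Let $\ka$ be an infinite regular cardinal and let $\nu$ be any cardinal.
Then there is a cardinal-preserving $\ka$-closed $\ka^{++}$-c.c.\ partial order which
forces that $2^\ka\ge\nu$ and that, for $\al>0$, there is a $(\ka,\al)$-space if and
only if $\al<\ka^{+4}$.
\end{theorem}

Here {\em $\ka$-closed} means that small descending sequences have lower bounds.

\begin{corollary}
If ZFC is consistent, then so is each of the following.
\begin{enumerate}[(1)]
\item There are LLSP spaces of width $\om_1$ and all non-zero heights below $\om_5$.
\item There are LCS spaces of width $\om$ and all non-zero heights below $\om_4$.
\end{enumerate}
\end{corollary}

The spaces in \cite{bs-note} are added by $\ka^+$-c.c.\ forcings. We show in Section 4
that no such forcing over a model of GCH adds a $(\ka,\ka^{+++})$-space, so a different
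kind of forcing is needed. (For earlier non-existence results, in Cohen extensions,
see \cite{JSSS}.)

In our space, membership in cones is computed along Todorcevic's walks \cite{To} on a
$\square_{\ka^{++}}$-sequence. This yields the $\ka^{++}$-c.c. To preserve $\ka^+$ we
use his method of elementary submodels as side conditions. Side conditions were applied
to height $\ka^{++}$ by Veli\v{c}kovi\'c and Venturi \cite{VV}, and by
Asper\'o--Bagaria and Mota--Weiss (see \cite{MW}). The idea of letting a model
constrain only its own coordinates appears in Asper\'o and Mota \cite{AM}, and squares
are used to control intersections of models in Mitchell \cite{Mi}. We impose no
symmetry on the models in a condition. The price is that an amalgam of two conditions
must be repaired by adding new levels, and this is the main step of the proof.

We do not know whether a $(\ka,\ka^{+4})$-space, let alone one of arbitrary height, can
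consistently exist. We show only that no $\ka^{++}$-c.c.\ forcing over a model of GCH
adds one.

\section{Construction of a space of width $\ka$ and height $\ka^{+++}$}

\begin{definition}
{\em A $(\ka,\al)$-space $X$ is {\em admissible} if there is a cone $U(x)$ on each point
$x$ such that, whenever $t\in I_{\xi+1}(X)$ and $S_t=U(t)\cap I_\xi(X)$, the set
$U(t)\setminus\{t\}$ is the disjoint union of the $U(s)$ for $s\in S_t$, and the sets
$S_t$ are pairwise disjoint.}
\end{definition}

This is a variant of \cite[Definitions 3.1]{MS1}. In this section we put $\mu=\ka^+$,
$\theta=\ka^{++}$ and $\la=\ka^{+++}$, and we prove the following result.

\begin{theorem}\label{force}
Assume GCH, $\square_\mu$ and $\square_\theta$. Then there is a cardinal-preserving
$\ka$-closed $\theta$-c.c.\ partial order $\PP$ which adds an admissible
$(\ka,\la)$-space. Such a space also exists in every further extension with no new
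small sequences of ordinals.
\end{theorem}

We need some preparation. Fix a $\square_\theta$-sequence
$\langle C_\ga:\ga<\la\rangle$. So, for limit $\ga$ the set $C_\ga$ is club in $\ga$,
$o(\ga)=\otp C_\ga\le\theta$, and $C_\be=C_\ga\cap\be$ for each limit point $\be<\ga$ of
$C_\ga$. We let $C_0=\emptyset$ and $C_{\ga+1}=\{\ga\}$. Fix also a
$\square_\mu$-sequence $\langle D_\xi:\xi<\theta\rangle$.

Write $\be\prec\ga$ if $\be<\ga$ is a limit point of $C_\ga$. This is a tree order, and
$\be\prec\ga$ implies $o(\be)<\theta$. For $\al<\ga$ let
$c_\ga(\al)=\min(C_\ga\setminus\al)$. For $d\subset\theta$, let $C_\ga[d]$ be the image
of $d\cap o(\ga)$ under the increasing enumeration of $C_\ga$.

Let $\mathfrak A$ be $(H(\la),\in)$ expanded by a well-order and the two square
sequences. A {\em model} is a set $M=K\cap(\ga+1)$, where $K$ is an elementary submodel
of $\mathfrak A$, $\ka\subset K$ and $\theta\le\ga\in K\cap\la$. For $\al\le\max M$ put
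$r_M(\al)=\min(M\setminus\al)$. If $\al\notin M$, $\al<\ga\in M$ and $\tau=r_M(\al)$,
then $\tau$ is a limit ordinal and
\begin{equation}\label{step}
\text{either } \tau\preceq\ga \text{ and } c_\ga(\al)=c_\tau(\al),
\quad\text{or } c_\ga(\al)=c_\ga(\tau)\in M.
\end{equation}
Indeed, if $\tau\not\preceq\ga$ then $\sup(C_\ga\cap\tau)$ lies in $M\cap\tau$, and so
below $\al$.

Let $\wM=\{\be:\be\preceq\ga\text{ for some }\ga\in M\}$. By \eqref{step}, every
$\be\in\wM$ satisfies $\be\preceq r_M(\be)$. Hence $M\cap C_\be=C_\be[M\cap\theta]$ for
$\be\in\wM$, and
\begin{equation}\label{hat}
c_\ga(\al)\in M\cup\{\al\}\quad\text{whenever } \al<\ga \text{ are in } \wM.
\end{equation}

If $M$ is a model of size $\ka$, then $\de_M=M\cap\mu$ is an ordinal. Let $\cS$ be the
set of models $M$ of size $\ka$ such that $D_e\subset M$ and $\otp D_e=\de_M$, where
$e=\sup(M\cap\theta)$.

\begin{lemma}\label{models}
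Let $M,N,N'\in\cS$.
\begin{enumerate}[(a)]
\item Suppose $\de_M\le\de_N$ and $\be\in\wM\cap N$. Then $M\cap N\cap C_\be$ is an
initial segment of $M\cap C_\be$. If moreover $\be\in M$ and $o(\be)<\theta$, then
$M\cap C_\be\subset N$.
\item If $\de_M\le\de_N,\de_{N'}$ and $\zeta\in M\cap N\cap N'$, then one of
$M\cap N\cap\zeta$ and $M\cap N'\cap\zeta$ includes the other.
\item If $\ep$ is a limit point of $N$, then $o(\ep)<\theta$ and
$C_\ep[D_{o(\ep)}]\subset N$.
\item If $\ep\notin M$ is a limit point of both $M$ and $N$, then $\de_M\le\de_N$ and
$M\cap C_\ep\subset N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\de_M\le\de_N$ and $0<\xi\in M\cap N\cap\theta$. The least surjection
$\mu\to\xi$ maps $\de_M$ onto $M\cap\xi$ and $\de_N$ onto $N\cap\xi$. So,
\begin{equation}\label{init}
M\cap N\cap\theta \text{ is an initial segment of } M\cap\theta.
\end{equation}
This gives (a) via the enumeration of $C_\be$, and (b) via the least injection
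$\zeta\to\theta$.

Now let $\ep$ be a limit point of $N$ and put $e=o(\ep)$. Then $e<\theta$ because
$\cf\ep\le\ka$. By elementarity, $\ep\preceq r_N(\ep)$ and
$N\cap C_\ep=C_\ep[N\cap\theta]$ is cofinal in $\ep$. Thus $e$ is a limit point of $N$,
and $e\in N$ if and only if $\ep\in N$.

If $e\in N$, then $\otp D_e\in N\cap\mu$, so $\otp D_e<\de_N$ and $D_e\subset N$. If
$e\notin N$, we claim that $\otp D_e=\de_N$ and $D_e\subset N$. For
$e=\sup(N\cap\theta)$ this holds by the definition of $\cS$. Otherwise
$\xi=r_N(e)<\theta$ has cofinality $\mu$, and $D_e$ consists of the first $\de_N$
elements of $D_\xi$. This proves (c).

In the situation of (d), it follows that $\de_M=\otp D_e\le\de_N$ and
$D_e\subset M\cap N$. So $M\cap e\subset N$ by \eqref{init}, and therefore
$M\cap C_\ep\subset N$.
\end{proof}

For $\cN\subset\cS$, a set $a\subset\la$ is {\em $\cN$-closed} if for all $\al<\ga$ in
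$a$ we have $c_\ga(\al)\in a$, and also $r_N(\al)\in a$ whenever $\ga\in N\in\cN$.

\begin{lemma}\label{closure}
Let $\cN\subset\cS$ be small, let $\ga<\la$, and let $h:\la\to\la$ satisfy
$h(\al)\le\al$ for all $\al$. Then each small subset of $\ga$ is included in a small
$\cN$-closed subset of $\ga$ which is closed under $h$.
\end{lemma}

\begin{proof}
For $\ka>\om$, close off in $\om$ steps. For $\ka=\om$ we prove the following by
induction on $\ga$. Let $a\subset\ga$ be finite, and let $\mathcal E$ be a finite family
of sets, each in $\cS$ or of the form $C_\eta$. Then there is a finite $h$-closed $b$
with $a\subset b\subset\ga$ such that $\min(E\setminus\al)\in b$ whenever $\al\in b$,
$E\in\mathcal E\cup\{C_\be:\be\in b\}$ and $E\cap[\al,\ga)\ne\emptyset$.

Let $\ga>0$. There is $\ga'<\ga$ with $a\subset\ga'+1$ such that every $E\in\mathcal E$
meeting $[\ga',\ga)$ contains $\ga'$. This is clear if $\ga$ is a successor. If $\ga$ is
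a limit, then by coherence and Lemma \ref{models}(c) the members of $\mathcal E$ which
are cofinal in $\ga$ include a common cofinal subset of $\ga$, and we take a large
enough $\ga'$ from it. Apply the induction hypothesis to $\ga'$,
$(a\cup\{h(\ga')\})\cap\ga'$ and $\mathcal E\cup\{C_{\ga'}\}$, and add $\ga'$ to the
resulting set.
\end{proof}

Now we define the forcing. The elements of $I_\al=\{\al\}\times\ka$ are the {\em points
of level $\al$}, and $\pi(x)$ denotes the level of $x$. Let $\infty$ be an extra symbol.
A {\em structure} is a small set $X$ of points together with values
\[
f_\ga(x)\in(X\cap I_\ga)\cup\{\infty\}\qquad(x\in X,\ \pi(x)\le\ga<\la)
\]
such that $f_{\pi(x)}(x)=x$. The intended meaning is that $f_\ga(x)$ is the point of
level $\ga$ whose cone contains $x$, if there is one. We put $f_\ga(\infty)=\infty$,
$\tp(\infty)=\emptyset$ and $\tp(x)=\{f_\ga(x):\ga\ge\pi(x)\}\setminus\{\infty\}$.

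For $\pi(x)\le\be\le\ga$, we say that $x$ {\em respects} $(\be,\ga)$ if
$f_\ga(x)=f_\ga(f_\be(x))$. This is automatic if $\be=\pi(x)$, if $\be=\ga$, or if $X$
has no point of level $\ga$.

\begin{definition}
{\em Let $\cN\subset\cS$. A triple $\al<\be<\ga$ is an {\em $\cN$-triangle} if one of
the following holds:
\begin{enumerate}[(T1)]
\item $\be=c_\ga(\al)$;
\item $\al\in C_\be$, $\be\prec\ga$, and there is $N\in\cN$, called a {\em witness},
with $\ga\in N$ and $\be=r_N(\al)$.
\end{enumerate}
A condition in $\PP$ is a triple $p=\langle X_p,f^p,\cN_p\rangle$, where
$\langle X_p,f^p\rangle$ is a structure, $\cN_p\subset\cS$ is small, and for every
$\cN_p$-triangle $(\al,\be,\ga)$ every $x\in X_p\cap I_\al$ respects $(\be,\ga)$.

We put $q\le p$ if $X_p\subset X_q$, $\cN_p\subset\cN_q$, and for each $x\in X_q$ there
is $w\in X_p\cup\{\infty\}$ with
\[
\tp_q(x)\cap X_p=\tp_p(w),
\]
where $w=x$ if $x\in X_p$.}
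\end{definition}

This relation is transitive. Along a descending sequence, a value $f_\ga(x)$ changes at
most once, from $\infty$ to a point. The eventual values define a lower bound for any
small descending sequence, so $\PP$ is $\ka$-closed.

\begin{lemma}\label{factor}
Let $p\in\PP$ and let $N$ be a model. Assume that either $N\in\cN_p$, or
$\cf r_N(\al)=\theta$ for every $\al<\max N$ outside $N$. If $x\in X_p\cap I_\al$ and
$\al\le\ga\in N$, then $x$ respects $(r_N(\al),\ga)$.
\end{lemma}

\begin{proof}
We argue by induction on $\ga$. Put $\be=r_N(\al)$ and $\eta=c_\ga(\al)$; we may assume
that $\al<\be<\ga$. If $\be\not\prec\ga$, then $\eta=c_\ga(\be)\in N$ by \eqref{step}.
By (T1) and the induction hypothesis,
\[
f_\ga(x)=f_\ga f_\eta(x)=f_\ga f_\eta f_\be(x)=f_\ga f_\be(x).
\]
If $\be\prec\ga$, then $\cf\be<\theta$ and so $N\in\cN_p$. In this case
$\eta=c_\be(\al)$ and $(\eta,\be,\ga)$ satisfies (T2). Hence
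$f_\ga(x)=f_\ga f_\eta(x)=f_\ga f_\be f_\eta(x)=f_\ga f_\be(x)$.
\end{proof}

Let $y$ be a point of a structure and let $b\subset\pi(y)$ be small. To {\em attach a
thread to $y$ along $b$} means to add new points $y^\nu\in I_\nu$ for $\nu\in b$, and to
put, for $\ga\ge\nu$,
\[
f_\ga(y^\nu)=
\begin{cases}
y^\ga&\text{if }\ga\in b,\\
f_\ga(y)&\text{if }\ga\ge\pi(y),\\
\infty&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{thread}
Let $p\in\PP$, let $a$ be a small $\cN_p$-closed set containing the levels of the points
of $X_p$, and let $y\in X_p$ and $\al<\pi(y)$. Attaching a thread to $y$ along
$a\cap[\al,\pi(y))$ gives a condition $q\le p$, and the new points $x$ satisfy
$\tp_q(x)\cap X_p=\tp_p(y)$.
\end{lemma}

\begin{proof}
Consider a new point $y^\nu$ and a triangle $(\nu,\be,\ga)$. We may assume that
$\ga\in a$, and then $\be\in a$. If $\be\le\pi(y)$, then $y^\nu$ respects $(\be,\ga)$ by
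definition. Otherwise it does so because $y$ does, by (T1) or Lemma \ref{factor}.
\end{proof}

Fix a large regular cardinal $\chi$. The next lemma will give both the chain condition
and the preservation of $\mu$.

\begin{lemma}\label{amalg}
Let $K$ be an elementary submodel of $H(\chi)$, closed under small sequences, with
$\ka\subset K$. Suppose that $K$ contains $\mathfrak A$, $\PP$, an ordinal
$\ga^*\in[\theta,\la)$ and a downward closed set $O\subset\PP$. Put
$M=K\cap(\ga^*+1)$, and let $p\in O$ have no point of level above $\ga^*$. Assume that
either
\begin{enumerate}[(A)]
\item $|K|=\ka$ and $M\in\cN_p$, or
\item $|K|=\mu\subset K$ and $K$ is closed under $\ka$-sequences.
\end{enumerate}
Then $p$ is compatible with a member of $O\cap K$.
\end{lemma}

\begin{proof}
In case (B), $r_M(\al)$ has cofinality $\theta$ for every $\al<\ga^*$ outside $M$. So,
Lemma \ref{factor} applies to $M$ in both cases. We proceed in three steps.

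\head{Step 1. Reflecting $p$ into $K$.}
By Lemma \ref{closure}, take a small $\cN_p$-closed set $a$ with maximum $\ga^*$ which
contains the levels of the points of $X_p$, and contains $\sup(M\cap\al)$ for each
$\al\in a\setminus M$. Then $a$ is closed under $r_M$. In case (A) this is immediate. In
case (B), let $\al\in a\setminus M$ and $\ga=\min((a\cap M)\setminus\al)$. If
$\ga\ne r_M(\al)$, then \eqref{step} gives $c_\ga(\al)\in a\cap M$, against the
minimality of $\ga$.

Put $R=a\cap M$ and $\Gamma=\{r_M(\al):\al\in a\setminus M\}\subset R$. For
$\tau\in\Gamma$ let $\ep_\tau=\sup(M\cap\tau)$. Then $\ep_\tau\in a\setminus M$,
$\ep_\tau\prec\tau$ and $\cf\ep_\tau\ge\ka$; in case (B), $\cf\ep_\tau=\mu$. The
intervals $[\ep_\tau,\tau)$ cover $a\setminus M$.

Extend $p$ by attaching to each $w\in X_p\cap I_\tau$, $\tau\in\Gamma$, a thread along
$a\cap[\ep_\tau,\tau)$. So, we may assume that each such $w$ has a point
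$\sigma(w)\in X_p\cap I_{\ep_\tau}$ with $f^p_\tau(\sigma(w))=w$. Put
$\sigma(\infty)=\infty$.

For $\tau\in\Gamma$ choose $\zeta_\tau\in M\cap C_\tau$ above $a\cap\ep_\tau$, and above
$E\cap\ep_\tau$ for each $E\in\cN_p\cup\{C_\ga:\ga\in a\}$ which is not cofinal in
$\ep_\tau$. Let $J_\tau$ be the open interval $(\zeta_\tau,\ep_\tau)$, and let
$J=\bigcup_{\tau\in\Gamma}J_\tau$. These intervals are disjoint from each other and from
$a$. Moreover:
\begin{enumerate}[(J1)]
\item If $\ga\in a$ and $C_\ga$ meets $J_\tau$, then
$C_\ga\cap\ep_\tau=C_\tau\cap\ep_\tau$.
\item If $N\in\cN_p$ meets $J_\tau$, then we are in case (A), $\de_M\le\de_N$ and
$M\cap C_\tau\subset N$. In particular, $\zeta_\tau\in N$.
\item If $N\in\cN_p$ and $\ga\in N\cap\wM\cap J_\tau$, then
$M\cap C_\ga\cap(\zeta_\tau+1)\subset N$.
\end{enumerate}
Here (J1) holds by coherence and (J2) by Lemma \ref{models}(d). For (J3), note that
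$c_\ga(\zeta_\tau)=c_{r_M(\ga)}(\zeta_\tau)$ belongs to $M\cap N$, and use Lemma
\ref{models}(a).

Consider the following properties of a condition $q$:
\begin{enumerate}[(Q1)]
\item $q$ has the same points as $p$ on the levels in $R$, and $f^q_\ga=f^p_\ga$ on these
points for $\ga\in R$.
\item Every other $x\in X_q$ has its level in $(\zeta_\tau,\tau)$ for some
$\tau\in\Gamma$, and respects $(\tau,\ga)$ for all $\ga\in R\setminus\tau$.
\end{enumerate}
The parameters are small subsets of $K$, hence elements of $K$, and $p$ has both
properties by Lemma \ref{factor}. So, there is $q\in O\cap K$ with (Q1) and (Q2). The
levels of its points lie in $R\cup(M\cap J)$, and each member of $\cN_q$ is a subset of
$K$. Put $\cN=\cN_p\cup\cN_q$. From now on, triangles are $\cN$-triangles.

\head{Step 2. A first amalgam.}
Let $H=X_p\cup X_q$. For $x\in H$ define
\[
[x]_p=
\begin{cases}
x&\text{if }x\in X_p,\\
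\sigma(f^q_\tau(x))&\text{if }\pi(x)\in J_\tau,
\end{cases}
\qquad
[x]_q=
\begin{cases}
x&\text{if }x\in X_q,\\
f^p_\tau(x)&\text{if }\pi(x)\in[\ep_\tau,\tau),
\end{cases}
\]
and let $[\infty]_p=[\infty]_q=\infty$. For $\ga\ge\pi(x)$ put
\[
g_\ga(x)=
\begin{cases}
f^p_\ga([x]_p)&\text{if }\ga\in a,\\
f^q_\ga([x]_q)&\text{if }\ga\in M,\\
\infty&\text{otherwise.}
\end{cases}
\]
The first two clauses agree on $R$, by Lemma \ref{factor}, (Q1) and (Q2). So,
$\langle H,g\rangle$ is a structure, and in it
\begin{equation}\label{types}
\tp(x)\cap X_p=\tp_p([x]_p)\quad\text{and}\quad\tp(x)\cap X_q=\tp_q([x]_q).
\end{equation}

\claim{1}{Let $x\in H\cap I_\al$, and let $(\al,\be,\ga)$ satisfy (T2) with a witness
$N\in\cN_p$, where $\ga\in\wM\cap J_\tau$. Then either $[g_\be(x)]_q=[x]_q$, or
$\al\in M\cap J_\tau$ and $\be\in J_\tau\setminus M$.}

\begin{proof}
Note that $\al\in C_\be\subset C_\ga$ and $\al\notin N$. If $\al>\zeta_\tau$, then
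$\al\in M\cap J_\tau$. Since $o(\be)<\theta$, (J2) and Lemma \ref{models}(a) show that
$\be\notin M$.

If $\al\le\zeta_\tau$, then $\al\notin M$ by (J3). So $x\in X_p$, and
$\tau'=r_M(\al)\le\zeta_\tau$ belongs to $\Gamma$. As
$\al\in C_{r_M(\ga)}\setminus M$, \eqref{step} gives $\tau'\prec r_M(\ga)$, and so
$\tau'\in C_\ga$. By (J3), $\tau'\in N$. Hence $\be\le\tau'$ and $\be\in a$. By Lemma
\ref{factor} we have $f^p_{\tau'}f^p_\be(x)=f^p_{\tau'}(x)$, which is the first
alternative.
\end{proof}

Call a triangle $(\al,\be,\ga)$ {\em exceptional} if it satisfies (T2) with a witness in
$\cN_p$, its entries lie in a single $J_\tau$, $\al,\ga\in M$ and $\be\notin M$.

\claim{2}{If $(\al,\be,\ga)$ is a non-exceptional triangle, then each
$x\in H\cap I_\al$ respects $(\be,\ga)$ in $\langle H,g\rangle$.}

\begin{proof}
We may assume that $\ga\in a\cup(M\cap J)$. Suppose first that the triangle has a
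witness $N\in\cN_q$. Then $\be,\ga\in M$, and $[x]_q$ is $\infty$ or has level
$r_M(\al)\in[\al,\be]$. So, Lemma \ref{factor} for $q$ gives the conclusion. In what
follows, the triangle satisfies (T1) or has a witness $N\in\cN_p$.

\head{Case 1.} $\ga\in a$.

If $x\in X_p$, then $\be\in a$ and we use that $p$ is a condition. So let
$\al\in M\cap J_\tau$. If $\be\ge\ep_\tau$, then $\be$ is $c_\ga(\ep_\tau)$ or
$r_N(\ep_\tau)$. Thus $\be\in a$, and $[x]_p$ respects $(\be,\ga)$ in $p$, by (T1) or
Lemma \ref{factor}.

If $\be<\ep_\tau$, then $C_\ga\cap\ep_\tau=C_\tau\cap\ep_\tau$ by (J1). Now (T2) is
impossible, since it would give $\al\in(M\cap C_\tau)\setminus N$, against (J2). Hence
$\be=c_\tau(\al)\in M$ and $f^q_\tau f^q_\be(x)=f^q_\tau(x)$. So
$[g_\be(x)]_p=[x]_p$, which suffices.

\head{Case 2.} $\ga\in M\cap J$.

For (T2), use Claim 1. Assume (T1). If $\al\in M$, then $\be\in M$ and we use that $q$ is
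a condition. Otherwise let $\tau=r_M(\al)\in\Gamma$ and apply \eqref{step}. Either
$\be=c_\ga(\tau)\in M$, and then $[x]_q$ respects $(\be,\ga)$ in $q$; or
$\be=c_\tau(\al)\in a$, and then $[g_\be(x)]_q=[x]_q$.
\end{proof}

In case (B) there are no exceptional triangles, by (J2). So,
$\langle H,g,\cN\rangle$ is a common extension of $p$ and $q$. Assume from now on that we
are in case (A).

\head{Step 3. Repairing the exceptional triangles.}
New points will be placed on levels in $\wM\cap J$. Put $L=a\cup(\wM\cap J)$.

\claim{3}{Let $\al<\ga\in L$.
\begin{enumerate}[(a)]
\item If $H\cap I_\al\ne\emptyset$, then $c_\ga(\al)\in a\cup M$.
\item If $\al\in\wM\cap J_\tau$ and $(\al,\be,\ga)$ is a triangle with $\be\in J_\tau$,
then $\be\in\wM$.
\end{enumerate}}

\begin{proof}
Suppose first that $\ga\in\wM$. Then $c_\ga(\al)=c_{r_M(\ga)}(\al)$. This lies in $M$ if
$\al\in M$, and in $a\cup M$ if $\al\in a\setminus M$, by \eqref{step}. Part (b) follows
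from \eqref{hat} for (T1), and from $\be\prec\ga$ for (T2).

Now let $\ga\in a$. The case $\al\in a$ is clear, so let $\al\in J_\tau$. If $C_\ga$
misses $J_\tau$, then $c_\ga(\al)=c_\ga(\ep_\tau)\in a$ and (b) is vacuous. Otherwise
(J1) allows us to replace $\ga$ by $\tau\in M$ in the preceding argument.
\end{proof}

Say that $\nu\in\wM\cap J$ is {\em critical for} $N\in\cN_p$ if $\nu\in N$ and
$M\cap C_\nu\not\subset N$.

\claim{4}{If $\nu\in J_\tau$ is critical for $N$, then there is exactly one
$s\in M\cap N$ with $\nu\preceq s$. It lies in $J_\tau$ and does not depend on $N$.}

\begin{proof}
By (J2), $M\cap N$ is cofinal in $\ep_\tau$, so $s=\min((M\cap N)\setminus\nu)$ lies in
$J_\tau$. If $s\ne\nu$, then $\nu\notin M$, and $c_s(\nu)\in N\cap[\nu,s)$ is not in $M$.
Hence \eqref{step} gives $r_M(\nu)\preceq s$, and so $\nu\prec s$.

Suppose that $s<s'$ are in $M\cap N$ and $\nu\preceq s,s'$. Let $\Delta$ be the largest
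ordinal with $\Delta\preceq s,s'$. Then $\Delta\in M\cap N$ and
$\nu\preceq\Delta\prec s'$. Thus $o(\Delta)<\theta$, and Lemma \ref{models}(a) gives
$M\cap C_\nu\subset M\cap C_\Delta\subset N$, a contradiction.

Finally, suppose that $\nu$ is critical for $N$ and $N'$, with corresponding ordinals $s$
and $s'$. Take $\zeta\in M\cap C_\tau$ above both. By (J2) and Lemma \ref{models}(b), one
of $N,N'$ contains both $s$ and $s'$. So $s=s'$ by uniqueness.
\end{proof}

Denote this ordinal by $s(\nu)$. Our aim is to make level $\nu$ a copy of level $s(\nu)$.

Let $B$ be a small $\cN$-closed set containing $a$ and the levels of the points of $H$.
Let $\Lambda$ be the set of $\nu\in B\setminus M$ which are critical for some member of
$\cN_p$. For $y\in H$ with $\pi(y)\in J_\tau$ put
\[
b_y=B\cap\wM\cap J_\tau\cap\pi(y).
\]
We define a structure $\langle X,f\rangle$. The set $X$ consists of $H$ and distinct new
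points $y^\nu\in I_\nu$, for $y$ as above and $\nu\in b_y$. Put $\infty^\nu=\infty$. For
$x\in H$ and $\ga\ge\pi(x)$ let
\[
f_\ga(x)=
\begin{cases}
\bigl(g_{s(\ga)}(x)\bigr)^\ga&\text{if }\ga\in\Lambda,\\
g_\ga(x)&\text{otherwise.}
\end{cases}
\]
This makes sense by Claim 4. Then define $f$ on the points $y^\nu$ by the rule for a
thread attached to $y$ along $b_y$.

\claim{5}{For every triangle $(\al,\be,\ga)$, each $x\in X\cap I_\al$ respects
$(\be,\ga)$.}

\begin{proof}
We may assume that $X$ has a point of level $\ga$. Then $\ga\in B\cap L$, and hence
$\be\in B$. We distinguish four cases.

\head{Case 1.} $x\in H$ and $\be,\ga\notin\Lambda$.

The triangle is not exceptional, for otherwise $\be\in\Lambda$. Apply Claim 2.

\head{Case 2.} $x\in H$ and $\be\in\Lambda$.

Let $\be\in J_\tau$. By Claim 3(a) the triangle satisfies (T2), and its witness $N$ lies
in $\cN_p$ because $\be\notin M$. Since $\zeta_\tau\in N$, we have
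$\al\in M\cap J_\tau$. So, $\be$ is critical for $N$. If $\ga\in a$, then (J1) and (J2)
give $\al\in M\cap C_\tau\subset N$, which is false. Thus $\ga\in\wM\cap J$, and $\ga$ is
critical for $N$ too.

As $\be\prec\ga\preceq s(\ga)\in M\cap N$, Claim 4 gives $s(\ga)=s(\be)$. Put
$z=g_{s(\be)}(x)$, so that $f_\be(x)=z^\be$. If $\ga=s(\be)$, then
$f_\ga(x)=z=f_\ga(z^\be)$. Otherwise $\ga\in\Lambda$, and
$f_\ga(x)=z^\ga=f_\ga(z^\be)$.

\head{Case 3.} $x\in H$, $\be\notin\Lambda$ and $\ga\in\Lambda$.

Put $s=s(\ga)\in M$. It is enough to show that $g_s(x)=g_s(g_\be(x))$. For (T1), we have
$\be=c_s(\al)$ and Claim 2 applies. For (T2), the witness lies in $\cN_p$ because
$\ga\notin M$. The second alternative of Claim 1 would put $\be$ in $\Lambda$. So
$[g_\be(x)]_q=[x]_q$, which suffices.

\head{Case 4.} $x=y^\al$, where $y\in H$.

Put $\eta=\pi(y)$. If $\be<\eta$, then $\be\in b_y$ by Claim 3(b). So, for $\be\le\eta$
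the conclusion follows from the rule for threads. Let $\be>\eta$. We must show that $y$
respects $(\be,\ga)$. For (T1), the triple $(\eta,\be,\ga)$ also satisfies (T1), and the
previous cases apply.

For (T2), put $\eta'=c_\ga(\eta)=c_\be(\eta)$ and $y'=f_{\eta'}(y)$. By Claim 3(a),
$\eta'\notin\Lambda$, so $y'\in H\cup\{\infty\}$. The triple $(\eta',\be,\ga)$ satisfies
(T2) with the same witness. By the previous cases,
\[
f_\ga(y)=f_\ga(y')=f_\ga f_\be(y')=f_\ga f_\be(y).\qedhere
\]
\end{proof}

So, $u=\langle X,f,\cN\rangle$ is a condition. For $y\in H$ and $\nu\in b_y$, both
$\tp_u(y)\cap H$ and $\tp_u(y^\nu)\cap H$ equal the set $\tp(y)$ computed in
$\langle H,g\rangle$. The first of these equalities holds for all $y\in H$. Hence
$u\le p,q$ by \eqref{types}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{force}]
First we verify the $\theta$-c.c. Suppose that $A$ is an antichain of size $\theta$. Let
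$\ga^*\in[\theta,\la)$ bound the levels of all points in members of $A$, and let $O$ be
the downward closure of $A$. By GCH there is $K$ as in Lemma \ref{amalg}(B) with
$A\in K$. Any $p\in A\setminus K$ is then compatible with a member of $O\cap K$, and so
with a member of $A\cap K$. This is a contradiction.

Next we show that $\mu$ is preserved. Let $p_0\in\PP$ and let $\dot h$ name a function
from $\ka$ to $\mu$. For $i<\ka$ fix a maximal antichain $A_i$ deciding $\dot h(i)$. Let
$\ga^*\in[\theta,\la)$ bound the levels of the points in $p_0$ and in the members of all
the $A_i$.

Take an elementary submodel $W$ of $H(\chi)$ of size $\mu$, closed under $\ka$-sequences,
which includes $\mu$ and contains all these objects, $\PP$ and $\mathfrak A$. Take an
elementary submodel $K'\supset\ka$ of size $\ka$, closed under small sequences, which
contains the same objects and $W$. Then $K=K'\cap W$ is elementary and closed under small
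sequences. Put $M=K\cap(\ga^*+1)$. The ordinal $\xi=W\cap\theta$ lies in $K'$ and has
cofinality $\mu$. So, for $e=\sup(M\cap\theta)=\sup(K'\cap\xi)$, the set $D_e$ consists
of the first $\de_M$ elements of $D_\xi$ and is included in $M$. Hence $M\in\cS$.

Let $p_1$ be $p_0$ with $M$ added to $\cN_{p_0}$. This is a condition, because all points
of $p_0$ have their levels in $M$. Suppose that $r\in A_i$ and $p\le p_1,r$. Deleting
from $p$ the points of level above $\ga^*$, we still have a common extension of $p_1$ and
$r$. By Lemma \ref{amalg}(A), it is compatible with a member of $A_i\cap K$, which must
be $r$. Therefore $p_1$ forces that the range of $\dot h$ is included in $\de_M$. As
$\PP$ is also $\ka$-closed and $\theta$-c.c., it preserves all cardinals.

Now let $G$ be generic, and work in $V[G]$ or in an extension of it with no new small
sequences of ordinals. Any point $x$ can be added to a condition, with $\tp(x)=\{x\}$.
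Hence every small subset of $X=\la\times\ka$ is included in $X_p$ for some $p\in G$. For
$y\in X$ put
\[
U(y)=\{x\in X: y\in\tp_p(x)\text{ for some }p\in G\text{ with }x\in X_p\}.
\]
Then $y\in U(y)$, and the other points of $U(y)$ have level less than $\pi(y)$. Give $X$
the topology whose base consists of the small intersections of sets $U(y)$ and their
complements. It is Hausdorff and 0-dimensional, and small intersections of open sets are
open. For $p\in G$ and $y\in X_p$ let
\[
V_p(y)=U(y)\setminus\bigcup\{U(z):z\in X_p,\ \pi(z)<\pi(y)\}.
\]
If $x\in V_p(y)$, then $\{z\in X_p:x\in U(z)\}=\tp_p(w)$ for some
$w\in X_p\cup\{\infty\}$. This set contains $y$ and no point of lower level, so $w=y$.
Thus each $U(z)$ with $z\in X_p$ either includes $V_p(y)$ or is disjoint from it. It
follows that the sets $V_p(y)$ form a neighbourhood base at $y$.

The set $U(y)\setminus V_p(y)$ is covered by a small family of sets $U(z)$ with
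$\pi(z)<\pi(y)$. So, by induction on $\pi(y)$, every $U(y)$ is $\ka$-compact. By Lemmas
\ref{closure} and \ref{thread} and genericity, $V_p(y)$ meets $I_\al$ for every
$\al<\pi(y)$. Hence $I_\al(X)=I_\al$ for all $\al<\la$, and $X$ is a $(\ka,\la)$-space.

Finally, the cones $U(y)$ on the points of a given level are pairwise disjoint, and
$(\al,\xi,\xi+1)$ satisfies (T1) whenever $\al<\xi$. Therefore $X$ is admissible.
\end{proof}

\section{A stepping up theorem}

The next result is a version of \cite[Theorem 3.3]{MS1} for arbitrary $\ka$. The method,
inserting spaces between consecutive levels, is taken from there. We give the proof
because we also need the case $\ka=\om$.

\begin{theorem}\label{up}
Let $\la>\ka$ be a cardinal. If there is an admissible $(\ka,\la)$-space $T$, then there
is a $(\ka,\al)$-space whenever $0<\al<\la^+$.
\end{theorem}

\begin{proof}
We use induction on $\al$. For $\al\le\la$, take the first $\al$ levels of $T$.

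Given a $(\ka,\de)$-space, form the sum of $\ka$ copies of it, and add a point whose
basic neighbourhoods are the complements of the $\ka$-compact clopen sets. We obtain a
$\ka$-compact $(\ka,\de+1)$-space $Z_\de$ with $\ka$ isolated points and a single top
point. This settles the successor case.

Let $\al>\la$ be a limit ordinal. Replace $T$ by its first $\cf\al$ levels. Fix a
continuous strictly increasing sequence $\langle\al_\xi:\xi<\cf\al\rangle$ cofinal in
$\al$ with $\al_0=0$, and let $\al_\xi+\de_\xi=\al_{\xi+1}$. Let $U(x)$ and $S_t$ witness
admissibility. For $t\in I_{\xi+1}(T)$ we have $|S_t|=\ka$. Moreover, by
$\ka$-compactness, every neighbourhood of $t$ includes $U(s)$ for all but a small set of
$s\in S_t$.

For each such $t$, take a copy $Z^t$ of $Z_{\de_\xi}$ whose set of isolated points is
$S_t$, whose top point is $t$, and whose other points are new. Put
$Y=T\cup\bigcup_tZ^t$. Define $\varphi:Y\to T$ as the identity on $T$, with
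$\varphi(x)=t$ for $x\in Z^t\setminus S_t$. For $V\subset Z^t$ let
\[
V^*=(V\setminus S_t)\cup\bigcup\{\varphi^{-1}U(s):s\in V\cap S_t\}.
\]
If $x\in T$ has level $0$ or a limit level, its basic neighbourhoods in $Y$ are the sets
$\varphi^{-1}V$, where $V$ is a cone on $x$ in $T$. Any other $x\in Y$ lies in
$Z^t\setminus S_t$ for a unique $t$. Its basic neighbourhoods are the sets $V^*$, where
$V$ is a cone on $x$ in $Z^t$.

By the above remark on the neighbourhoods of $t$, the preimage under $\varphi$ of an open
set includes a basic neighbourhood of each of its points. Hence so does $V^*$ for open
$V\subset Z^t$. Thus we have defined neighbourhood bases of a topology in which $\varphi$
is continuous. Since $(Z^t)^*=\varphi^{-1}U(t)$, the set $V^*$ is clopen whenever $V$ is.
So, $Y$ is Hausdorff and 0-dimensional, and small intersections of open sets are open.

We show that $\varphi^{-1}U(y)$ is $\ka$-compact by induction on the level of $y$ in $T$.
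Fix an open cover of it. If this level is $0$ or a limit, a member of the cover includes
a basic neighbourhood of $y$. The rest is covered by a small family of sets
$\varphi^{-1}U(z)$ with $z$ of lower level. If $y=t$ has a successor level, cover the
closed set $Z^t\setminus S_t$ by a small family of cones $V$ of $Z^t$ such that each
$V^*$ lies in a member of the cover. Only a small set of points $s\in S_t$ is left, and
we apply the induction hypothesis to them.

Finally, assign rank $\al_\xi$ to the points of $I_\xi(T)$, and rank $\al_\xi+\eta$ to
the points of $I_\eta(Z^t)$ for $t\in I_{\xi+1}(T)$. In a basic neighbourhood of a point
of rank $\rho$, the other points have rank less than $\rho$, and for each $\rho'<\rho$
one of them has rank at least $\rho'$. So, the rank of a point is its level in $Y$, and
$Y$ is a $(\ka,\al)$-space.
\end{proof}

\section{Cardinal sequences of length $<\ka^{+4}$}

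In this section we bound the heights that can be reached under a given chain condition,
and then we prove Theorem \ref{main}. Now $\theta$ denotes any regular cardinal above
$\ka$.

\begin{theorem}\label{bound}
Let $\ka<\theta$ be infinite regular cardinals with $(\theta^+)^{<\theta}=\theta^+$. Let
$\mathbb Q$ be a $\theta$-c.c.\ partial order which preserves the regularity of $\ka$.
Then in $V^{\mathbb Q}$ there is no $(\ka,\al)$-space with $\al\ge\theta^{++}$.
\end{theorem}

\begin{proof}
Suppose otherwise. Passing below a condition, we may assume that $X$ is forced to be such
a space and that $U(x)$ is forced to be a cone on $x$ for each $x$. Write $I_\be$ for
$I_\be(X)$.

Let $\be<\ga<\theta^{++}$ with $\cf\be=\theta$. For $s\in I_\be$ and $t\in I_\ga$, one of
the sets $U(s)\cap U(t)$ and $U(s)\setminus U(t)$ omits $s$. That set is $\ka$-compact,
so the levels of its points are bounded below $\be$. There are at most $\ka$ such pairs
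$(s,t)$. Hence there is $e(\be,\ga)<\be$ such that
\begin{equation}\label{split}
U(s)\cap I_\al\subset U(t)\quad\text{or}\quad U(s)\cap I_\al\cap U(t)=\emptyset
\end{equation}
whenever $e(\be,\ga)\le\al<\be$, $s\in I_\be$ and $t\in I_\ga$. By the $\theta$-c.c.\ we
may enlarge the values of $e$, and so assume that $e\in V$ and that \eqref{split} is
forced.

Work in $V$. By pressing down, for each $\ga<\theta^{++}$ of cofinality $\theta^+$ there
is $\al_\ga<\ga$ such that
\[
A_\ga=\{\be\in(\al_\ga,\ga):\cf\be=\theta,\ e(\be,\ga)\le\al_\ga\}
\]
is unbounded in $\ga$. There is a stationary set $\Gamma$ of such $\ga$ on which
$\al_\ga$ has a constant value $\al$.

In the extension, for $\be>\al$ and $\ga\in\Gamma$ put
\[
F_\be=\bigcup_{s\in I_\be}(U(s)\cap I_\al)^2,\qquad
E_\ga=\bigcup_{\be\in A_\ga}F_\be .
\]
Since $|E_\ga|\le\ka$, the $\theta$-c.c.\ gives in $V$ a set $B_\ga\subset A_\ga$ of size
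less than $\theta$ such that $E_\ga=\bigcup\{F_\be:\be\in B_\ga\}$ is forced. Each
$B_\ga$ is bounded in $\ga$. Pressing down again and using
$(\theta^+)^{<\theta}=\theta^+$, we find $\ga<\ga'$ in $\Gamma$ with
$B_\ga=B_{\ga'}$. So, $E_\ga=E_{\ga'}$.

Choose $\be\in A_{\ga'}$ above $\ga$, a point $s\in I_\be$, and distinct points
$t,t'\in U(s)\cap I_\ga$. The open sets $U(s)\cap U(t)$ and $U(s)\setminus U(t)$ contain
$t$ and $t'$ respectively. Hence they contain points $x$ and $y$ of $I_\al$. Then
$(x,y)\in F_\be\subset E_{\ga'}=E_\ga$. So there are $\be'\in A_\ga$ and
$s'\in I_{\be'}$ with $x,y\in U(s')$. As $x\in U(t)$ and $y\notin U(t)$, this contradicts
\eqref{split} for the pair $(\be',\ga)$.
\end{proof}

Taking $\theta=\ka^+$, we see that the chain condition in Theorem \ref{force} is optimal.

\begin{corollary}
Assume GCH. No c.c.c.\ forcing adds an LCS space of width $\om$ and height $\om_3$. No
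$\om_2$-c.c.\ forcing which preserves $\om_1$ adds an LLSP space of width $\om_1$ and
height $\om_4$. In particular, the bound $\om_4$ of \cite[Theorem 4.1]{MS1} is exact in
the model constructed there.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{main}]
In $L$, GCH holds, and so do $\square_{\ka^+}$ and $\square_{\ka^{++}}$ by \cite{Je}.
Force with the partial order $\PP$ of Theorem \ref{force}, and then add $\nu$ Cohen
subsets of $\ka$ with small conditions. Since $\ka^{<\ka}=\ka$ holds in $V^{\PP}$, the
second forcing is $\ka^+$-c.c.\ there. So, the iteration is $\ka$-closed and
$\ka^{++}$-c.c., it preserves cardinals, and it forces $2^\ka\ge\nu$.

By Theorem \ref{force}, the final model contains an admissible $(\ka,\ka^{+++})$-space.
By Theorem \ref{up}, it contains a $(\ka,\al)$-space whenever $0<\al<\ka^{+4}$. By
Theorem \ref{bound} with $\theta=\ka^{++}$, it contains no $(\ka,\al)$-space with
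$\al\ge\ka^{+4}$.
\end{proof}

\end{document}
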